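\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal O}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Ten exceptional Dehn surgeries]
{A short proof that there are at most\\ ten exceptional Dehn surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Throughout, $M$ is a compact orientable 3-manifold whose boundary is a torus and whose interior has a complete hyperbolic metric of finite volume. A slope $s$ on $\partial M$ is {\sl exceptional} if the Dehn filling $M(s)$ is not hyperbolic. Thurston \cite{Th} showed that only finitely many slopes are exceptional, and found that the figure-eight knot exterior has ten. Gordon \cite{Go} conjectured that this example is extremal in the following two senses. Both statements were proved by Lackenby and Meyerhoff \cite{LM}.

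\begin{theorem}\label{thm:ten}
The manifold $M$ has at most $10$ exceptional slopes.
\end{theorem}

\begin{theorem}\label{thm:eight}
Any two exceptional slopes $s_1,s_2$ on $\partial M$ have intersection number $\Delta(s_1,s_2)\le 8$.
\end{theorem}

The proof in \cite{LM} uses the Mom technology of Gabai, Meyerhoff and Milley, a computer search through a six-dimensional parameter space, and an analysis of the fillings of nine census manifolds. We give a proof that needs neither Mom technology nor a computer search. Its numerical part is one inequality in two variables, which comes down to evaluating explicit formulas at 24 points. Only one manifold has to be treated separately.

Let $A$ be the area of the maximal cusp torus of $M$, and measure lengths of slopes on this torus.

\begin{theorem}\label{thm:three}
Suppose that $M$ is not a Dehn filling of the Whitehead link exterior. Then every exceptional slope has length less than $3\sqrt A$, and no three exceptional slopes have pairwise intersection number $7$.
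\end{theorem}

For these manifolds, the first assertion gives Theorem \ref{thm:eight} at once. The second excludes the only configuration of eleven slopes that remains.

The main new ingredient is a version of the 6-theorem that gains in two ways. Unless $M$ is a filling of the Whitehead link exterior, no four horoballs form a cycle of tangencies, and this lowers the critical length. In addition, the bound depends on the {\sl direction} of the slope in the cusp torus, and three slopes with pairwise intersection number $7$ cannot all point in favourable directions.

Apart from textbook material, we quote two results. One is the geometrisation theorem \cite{MT}. The other is Martelli and Petronio's list of the exceptional fillings of the Whitehead link \cite{MP}, stated below as Theorem \ref{thm:MP}. Their work, which used SnapPea at one step, is also an input to \cite{LM}.

Section 2 reviews earlier work, and Section 3 sets up notation. The length bound is proved in Section 4 and a lower bound for $A$ in Section 5. We compare the two in Section 6 and count slopes in Section 7. Section 8 deals with the Whitehead link.

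\section{Historical background}

Slopes of length at most $L$ have intersection number at most $L^2/A$, so the geometric approach has been to decrease the critical length $L$ and to increase the lower bound on $A$. The $2\pi$-theorem of Gromov and Thurston, together with Adams' bound $A\ge\sqrt3$ \cite{Ad}, gives at most 24 exceptional slopes \cite{BH}. The 6-theorem of Agol \cite{Ag1} and Lackenby \cite{La}, together with Cao and Meyerhoff's bound $A\ge3.35$ \cite{CM}, gives 12. Lackenby and Meyerhoff reached 10 by making both $L$ and $A$ depend on the distances between horoballs.

Agol \cite{Ag2} proved that only finitely many $M$ have more than eight exceptional slopes. Gabai, Haraway, Meyerhoff, N.~Thurston and Yarmola \cite{GHMTY} later showed that the figure-eight knot exterior is the only one. Their proof also rests on a computer search in six real dimensions, followed by an enumeration of manifolds. Ichihara \cite{Ic} observed that Theorem \ref{thm:eight} implies Theorem \ref{thm:ten} if one grants the deep existence theorem for essential laminations due to Gabai and Mosher. We do not use that theorem, but we do use his count of integral and half-integral slopes.

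Several other ideas below come from earlier work. The punctured surfaces of Section 4 are of the kind used in \cite{Ag1,La}, and the idea of improving the 6-theorem by means of the second orthodistance is from \cite{LM}. Lambda lengths and the Delaunay condition are due to Penner \cite{Pe}; for complex lambda lengths, see Mathews \cite{Ma}. Bounding $A$ by enlarged discs with a limited number of overlaps is the method of \cite{CM,GMM1,LM}, and our radii are adapted from theirs. The Euler characteristic count in Lemma \ref{lem:euler} goes back to Fejes T\'oth \cite{FT}. That a short cycle of horoballs forces $M$ to be a filling of a known manifold is the theme of \cite{GMM1,GMM2,GHMTY}. We need only the simplest instance, and we prove it directly with the deformed octahedron of Thurston \cite{Th} and Neumann and Reid \cite{NR}.

\section{Horoball terminology and first results}

Write the interior of $M$ as $\mathbb H^3/\Gamma$, with $\Gamma\subset{\rm PSL}(2,\mathbb C)$. By a {\sl horoball} we mean a lift of the maximal cusp. One of them, $B_\infty$, is the region above height $1$ in upper half-space. Its stabiliser consists of the translations by a lattice $\Lambda\subset\mathbb C$ of co-area $A$. A slope is a primitive vector $\pm s\in\Lambda$, its length is $|s|$, and $\Delta(s_1,s_2)=|\im(\bar s_1s_2)|/A$.

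Represent the horoball $\gamma B_\infty$ by the first column $\xi=(\xi_1,\xi_2)$ of $\gamma$, which is defined up to sign. Its centre is $\xi_1/\xi_2$. The bracket $[\xi,\eta]=\det(\xi,\eta)$ is $\Gamma$-invariant. For distinct horoballs at distance $d$, its modulus is $e^{d/2}\ge1$, and we call this the {\sl lambda length} of the pair. As in \cite{GMM1,LM}, list the $\Gamma$-orbits of unordered pairs as {\sl classes} $\OO(1),\OO(2),\dots$, with lambda lengths $1=e_1\le e_2\le\cdots$ tending to infinity. After a rotation of $\mathbb C$, the pairs in $\OO(1)$ have bracket $\pm1$.

Let $(\xi,\eta,\zeta)$ be a cyclically ordered triple of distinct horoballs. Move $\xi$ to $B_\infty$ by an element of $\Gamma$. The vector from the centre of $\eta$ to the centre of $\zeta$ is then the {\sl corner} of the triple at $\xi$. Taking $\xi=(1,0)$, we see that it equals
\begin{equation}\label{eq:corner}
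h=\frac{[\eta,\zeta]}{[\xi,\eta]\,[\zeta,\xi]}.
\end{equation}
So the corners at $\xi$ and $\eta$ have product $[\xi,\eta]^{-2}$.

Call the centre of $B$ an {\sl $i$-centre} if $\{B_\infty,B\}\in\OO(i)$. By \eqref{eq:corner}, an $i$-centre and a $j$-centre whose horoballs form a pair in $\OO(k)$ are at distance
\begin{equation}\label{eq:dist}
e_k/(e_ie_j).
\end{equation}

As $\Gamma$ is torsion-free, none of its elements exchanges two horoballs. So the pairs in $\OO(i)$ can be oriented invariantly, and the $i$-centres form two distinct cosets of $\Lambda$. When studying a single class, we use an {\sl adapted coordinate}: translate an $i$-centre to $0$, and multiply the coordinate by the bracket $c$ of the class. Formula \eqref{eq:corner} then holds with all brackets divided by $c$. The two cosets are $\Lambda$ and some $X\ne\Lambda$, and $\Gamma$ contains
$$g_x(w)=x-1/w\qquad\text{for every }x\in X.$$
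Suppose that two pairs in $\OO(i)$ share a horoball. If one points towards it and the other away from it, the corner between them lies in $X$ or $-X$, according to their order. Otherwise the corner lies in $\Lambda$.

The next lemma is known \cite{GMM1}, and has a quick proof in this notation.

\begin{lemma}\label{lem:nnn}
No triple has all three sides in the same class.
\end{lemma}

\begin{proof}
At some vertex, one side would point in and the other out. In an adapted coordinate, the corner there is $\pm1$. So $\Gamma$ would contain $g_1$ or $g_{-1}$, and these have order $3$.
\end{proof}

\begin{lemma}\label{lem:crude}
We have $A\ge\sqrt3\,e_2^2$ and $A>2$.
\end{lemma}

\begin{proof}
The $1$-centres are at least $e_2$ apart, by Lemma \ref{lem:nnn}. Since the hexagonal circle packing is densest, $A\ge\sqrt3\,e_2^2$. This exceeds $2$ if $e_2\ge1.1$. If $e_2<1.1$, the $1$-centres and $2$-centres are all more than $0.82$ apart, so $A\ge2\sqrt3\,(0.82)^2>2$.
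\end{proof}

A {\sl square} is a cycle of four distinct horoballs whose four sides lie in the same class. It is {\sl short} if its sides are in $\OO(1)$, or if $e_2\le1.4$, its sides are in $\OO(2)$ and one of its diagonals is in $\OO(1)$.

\begin{theorem}\label{thm:square}
If there is a short square, then $M$ is a Dehn filling of the Whitehead link exterior.
\end{theorem}

This is proved in Section 8, using only the present section. {\sl In Sections 4 to 7 we assume that there is no short square.}

\section{A directional version of the 6-theorem}

Put $a=\min\{e_2,1.4\}$ and $b=\min\{e_3,1.4\}$. By \eqref{eq:corner}, the corners of a triple with lambda lengths $x,y,z$ have total length
$$H(x,y,z)=\frac{x^2+y^2+z^2}{xyz}.$$
On $[1,1.4]^3$, this function decreases in each variable. Define
\begin{gather*}
v_0=H(a,a,b)=\frac b{a^2}+\frac2b,\qquad v_1=H(1,a,a)=2+\frac1{a^2},\\
v_2=H(1,1,a)=a+\frac2a,\qquad v=\frac{v_1+2v_2}3,
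\end{gather*}
so that $v_0\le v_1\le v\le v_2$. Let $\sigma(\theta)=\min\{\sin^2\theta,\cos^2\theta\}$.

\begin{theorem}\label{thm:length}
If $s$ is exceptional, then for every $\theta\in\mathbb R$,
$$|\re(e^{-i\theta}s)|\le2\max\{v_0,\ v-\tfrac45\sigma(\theta)\}.$$
In particular, $|s|\le2v$.
\end{theorem}

We first find a punctured surface, then triangulate it, and then add up its corners. A properly embedded arc in a surface is {\sl essential} if it does not cut off a disc.

\begin{lemma}\label{lem:surface}
If $s$ is exceptional, there are a compact connected orientable surface $F$ and a map $f\colon(F,\partial F)\to(M,\partial M)$ with the following properties.
\begin{enumerate}
\item[(i)] No essential arc has image homotopic, rel endpoints, into $\partial M$.
\item[(ii)] $\chi(F)<0$, and at least $-\chi(F)$ components of $\partial F$ map to non-zero multiples of $s$.
\end{enumerate}
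\end{lemma}

\begin{proof}
Write $N=M(s)=M\cup V$, with $V$ a solid torus. Consider maps $f\colon(\Sigma,\partial\Sigma)\to(N,V)$ of four types:
\begin{enumerate}
\item a disc whose boundary is non-trivial in $\pi_1(V)$;
\item a sphere that is not null-homotopic;
\item a $\pi_1$-injective annulus whose spanning arc is not homotopic, rel endpoints, into $V$;
\item a $\pi_1$-injective torus.
\end{enumerate}
By geometrisation, $\pi_1(N)$ is finite, or $\pi_2(N)\ne0$, or $\pi_1(N)$ contains $\mathbb Z^2$. So some type occurs. Take the first one that does. By transversality, we can arrange that $n$ disjoint discs $D_i$ in the interior of $\Sigma$ map into $V$, and that the closure $F$ of their complement maps into $M$. Minimise $n$ over all maps of this type. Each $\partial D_i$ then maps to a non-zero multiple of $s$, since otherwise $D_i$ could be pushed into $\partial M$ and dropped from the list.

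Suppose that an essential arc $\alpha\subset F$ violates (i). Homotope $f$ so that a regular neighbourhood of $\alpha\cup\partial F$ maps into $\partial M$. Let $R$ be the component containing $\alpha$, together with the adjoining discs $D_i$. Then $f(R)\subset V$.

If $\alpha$ joins different components of $\partial F$, they are not both in $\partial\Sigma$, by the definition of type (3). So $R$ is a disc containing two of the $D_i$, or a collar containing one. We reduce $n$ by merging the two discs or by removing the collar. Hence both ends of $\alpha$ lie on the same component.

Suppose that a component of $\Sigma-\operatorname{int}R$ is a disc $D$. It contains some $D_i$, because $\alpha$ is essential. If $\partial D$ is non-trivial in $\pi_1(V)$, then $f|D$ has type (1). So $\Sigma$ is a disc too, and $D$ contains fewer than $n$ of the $D_i$, a contradiction. If $\partial D$ is trivial in $\pi_1(V)$, replace $f|D$ by a map into $V$. Now $R\cup D$ is a disc or collar that maps into $V$, and $n$ drops. In types (1), (3) and (4), the new map has the same type. In type (2), the old sphere is the sum of the new one and the sphere formed by the two maps on $D$. Both have fewer than $n$ discs, and one is not null-homotopic. Each case contradicts minimality.

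The remaining possibility is that $R$ is an essential annulus in an annulus or torus $\Sigma$. If $\Sigma$ is an annulus, one of the two complementary annuli has type (3) and fewer discs. If $\Sigma$ is a torus, the complementary annulus has type (3), for otherwise $f_*\pi_1(\Sigma)$ would lie in the cyclic image of $\pi_1(V)$. Both contradict our choices, and (i) follows.

The surface $F$ is not a sphere or a disc, since $\pi_2(M)=0$ and $\partial M$ is incompressible. It is not a torus, since every $\mathbb Z^2$ in $\pi_1(M)$ is peripheral and so has cyclic image in $\pi_1(N)$. It is not an annulus, by (i), since no non-trivial element of $\Gamma$ fixes two horoballs. Hence $0>\chi(F)=\chi(\Sigma)-n\ge-n$.
\end{proof}

Regard the components of $\partial F$ as punctures. By (i), each essential arc determines a pair of distinct horoballs up to the action of $\Gamma$. So it has a class and a lambda length. In the same way, each triangle of an ideal triangulation of $F$ determines a cyclically ordered triple.

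\begin{lemma}\label{lem:delaunay}
There is an ideal triangulation of $F$ in which the lambda lengths of each triangle are the side lengths of a non-degenerate Euclidean triangle, and the two Euclidean angles $\alpha,\alpha'$ opposite each edge satisfy $\cos\alpha+\cos\alpha'\ge0$.
\end{lemma}

\begin{proof}
For each triangle take the product of its three lambda lengths, and choose a triangulation that minimises the sum of these products. The minimum exists because $e_i\to\infty$. Let an edge of lambda length $x$ lie in triangles $(x,y,z)$ and $(x,y',z')$. We claim that
\begin{equation}\label{eq:del}
\frac{y^2+z^2-x^2}{2yz}+\frac{y'^2+z'^2-x^2}{2y'z'}\ge0.
\end{equation}
If the same triangle lies on both sides, both terms are positive. Otherwise the edge is a diagonal of a quadrilateral whose sides are $y,z,y',z'$ in cyclic order. Let $x'$ be the lambda length of the other diagonal. The Pl\"ucker relation among the brackets gives $xx'\le yy'+zz'$. So by minimality,
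\begin{align*}
x^2(yz+y'z')&\le xx'(zy'+yz')\le(yy'+zz')(zy'+yz')\\
&=y'z'(y^2+z^2)+yz(y'^2+z'^2),
\end{align*}
which is \eqref{eq:del}.

If $x\ge y+z$ in some triangle, choose an instance with $x$ largest. Then \eqref{eq:del} gives $|y'-z'|\ge x$, which is a larger instance. So the strict triangle inequalities hold, and \eqref{eq:del} reads $\cos\alpha+\cos\alpha'\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
Use this triangulation, and write $\sigma=\sigma(\theta)$. The corners around a puncture add up to the element of $\Lambda$ that the puncture represents. There are $-2\chi(F)$ triangles. So by Lemma \ref{lem:surface}(ii),
\begin{equation}\label{eq:mean}
|\re(e^{-i\theta}s)|\le 2\cdot\Big(\text{the mean over all triangles of }\sum_{\text{corners }h}|\re(e^{-i\theta}h)|\Big).
\end{equation}
Let $t_j$ be the proportion of triangles with exactly $j$ sides in $\OO(1)$. By Lemma \ref{lem:nnn}, $t_0+t_1+t_2=1$. Two triangles that each have two sides in $\OO(1)$ cannot be glued along their third sides. Indeed, their four horoballs would be distinct, by Lemma \ref{lem:surface}(i), and would form a short square. Counting the sides not in $\OO(1)$, we get
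\begin{equation}\label{eq:ears}
t_2\le2t_1+3t_0.
\end{equation}

\smallskip
\noindent{\sl Claim 1.} The mean of $\sum|h|$ is at most $t_0v_0+t_1v_1+t_2v_2$.

In a triangle with lambda lengths $x,y,z$ and opposite angles $\alpha,\beta,\gamma$,
$$\sum|h|=H(x,y,z)=\frac{2\cos\alpha}x+\frac{2\cos\beta}y+\frac{2\cos\gamma}z.$$
Keep the angles fixed, and lower each denominator to $1$, $a$ or $b$, according as the side lies in $\OO(1)$, in $\OO(2)$ or in a later class. By Lemma \ref{lem:delaunay}, the sum over all triangles does not decrease. If the new denominators are $x_0,y_0,z_0$, the new expression is at most $H(x_0,y_0,z_0)$. This is Wolstenholme's inequality: after multiplication by $x_0y_0z_0$, the difference is
$$(x_0-y_0\cos\gamma-z_0\cos\beta)^2+(y_0\sin\gamma-z_0\sin\beta)^2.$$
By Lemma \ref{lem:nnn} and the monotonicity of $H$, we have $H(x_0,y_0,z_0)\le v_j$ when $j$ sides lie in $\OO(1)$. This proves the claim.

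\smallskip
\noindent{\sl Claim 2.} In a triangle with one side in $\OO(1)$, the difference $\sum|h|-\sum|\re(e^{-i\theta}h)|$ is at least $\frac45\sigma$. In a triangle with two such sides, it is at least $\frac43\sigma$.

For $\rho,\rho'>0$ and any $\phi$,
\begin{align*}
\rho|\cos(\phi-\theta)|+\rho'|\cos(\phi+\theta)|
&\le\max_\pm|\rho e^{-i\theta}\pm\rho'e^{i\theta}|\\
&=\sqrt{(\rho+\rho')^2-4\rho\rho'\sigma}\ \le\ \rho+\rho'-\frac{2\rho\rho'}{\rho+\rho'}\,\sigma.
\end{align*}
The corners at the two ends of an $\OO(1)$ side are $h=\rho e^{i\phi}$ and $1/h$, where $\rho$ is the ratio of the other two lambda lengths. These lengths are at least $1$ and differ by less than $1$, so $\frac12<\rho<2$. Taking $\rho'=1/\rho$, we have $\rho+\rho'<\frac52$, which gives the first assertion. With two $\OO(1)$ sides, the corners are $h,1/h,1/h$, where $1\le\rho<2$. Taking $\rho'=2/\rho$, we have $\rho+\rho'\le3$, which gives the second.

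\smallskip
The mean in \eqref{eq:mean} is therefore at most
$$t_0v_0+t_1(v_1-\tfrac45\sigma)+t_2(v_2-\tfrac43\sigma).$$
By \eqref{eq:ears}, the point $(t_0,t_1,t_2)$ is a convex combination of $(1,0,0)$, $(0,1,0)$, $(0,\frac13,\frac23)$ and $(\frac14,0,\frac34)$. At the first of these, the expression equals $v_0$. At the others it is at most $v-\frac45\sigma$. For the last point we use $v_0\le3/a$, which gives
$$v-\frac{v_0+3v_2}4\ge\frac{(a-1)(7a-a^2-4)}{12a^2}\ge0.$$
This proves the theorem.
\end{proof}

\section{The area of the cusp torus}

We place discs at the $1$-, $2$- and $3$-centres and subtract their overlaps.

\begin{lemma}\label{lem:euler}
Take a $\Lambda$-invariant family of discs in $\mathbb C$ with distinct centres, forming $n$ orbits. There is a set of at most $3n$ orbits of unordered pairs of discs such that $A$ is at least the total area of the $n$ discs minus the total area of overlap of these pairs.
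\end{lemma}

\begin{proof}
For a disc $D_i$ with centre $w_i$ and radius $R_i$, put $f_i(w)=|w-w_i|^2-R_i^2$. Let $C_i$ be the convex cell on which $f_i\le f_j$ for all $j$. The cap $D_i\cap\{f_j\le f_i\}$ and the cap $D_j\cap\{f_i\le f_j\}$ together make up $D_i\cap D_j$, and they meet only along a line.

If $C_i$ has non-empty interior, then $D_i-C_i$ is covered by the caps coming from the sides of $C_i$. Such cells tile the torus $\mathbb C/\Lambda$. By Euler's formula, this tiling has at most three times as many edges as cells. If $C_i$ has empty interior, then Helly's theorem, applied to the open half-planes $\{f_i<f_j\}$, shows that three caps cover $D_i$. So at most $3n$ orbits of pairs are used, and each cap is used at most once. Now apply $A\ge\sum\operatorname{Area}(D_i\cap C_i)$.
\end{proof}

Consider two discs with radii $R,R'$ and centres at distance $d\le S=R+R'$. As $d$ grows, their overlap shrinks at a rate equal to the length of the common chord, if there is one. That length is
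$$\sqrt{(S^2-d^2)\big(1-(R-R')^2/d^2\big)}\le\sqrt{2S(S-d)}.$$
Integrating, and then using the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:lens}
\text{overlap}\ \le\ \tfrac23\sqrt{2S}\,(S-d)^{3/2}\ \le\ \psi(S,d):=(S-d)\big(\tfrac{11}9S-d\big).
\end{equation}

Define
$$r_1=\frac b2,\qquad r_2=\frac ba-\frac b2,\qquad r_3=\frac1{ab}-r_2,$$
all of which lie in $(0,0.7]$. Put $R_i=r_i+0.03$ and $S_{ij}=R_i+R_j$, and let
\begin{align*}
\Psi_2&=\psi(S_{11},a)+2\psi(S_{12},1/a)+2\psi(S_{12},1)+\psi(S_{22},1/a^2),\\
\Psi_3&=\Psi_2+2\psi(S_{13},1/b),\\
A_2&=2\pi(R_1^2+R_2^2)-\Psi_2-0.11,\\
A_3&=2\pi(R_1^2+R_2^2+R_3^2)-\Psi_3-0.185.
\end{align*}

\begin{theorem}\label{thm:area}
If $e_3\le1.4$, then $A\ge A_3$. If $e_2\le1.4<e_3$, then $A\ge A_2$.
\end{theorem}

\begin{proof}
Suppose first that $e_3\le1.4$, so that $a=e_2$ and $b=e_3$. Place a disc of radius $R_i$ at each $i$-centre, for $i=1,2,3$. This gives six orbits of discs. Two discs determine a triple of horoballs, the third being $B_\infty$. Call the pair of discs {\sl special} if the sides of this triple have classes $(1,1,2)$, $(1,2,2)$ or $(1,1,3)$, in some order. Call it {\sl ordinary} otherwise.

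There is at most one $\Gamma$-orbit of triples of each of these three kinds. For if there were two, we could place them along the side whose class is not repeated, and obtain a short square. Each orbit of triples gives at most three $\Lambda$-orbits of pairs of discs, one for each vertex. By \eqref{eq:dist}, they are as follows, where $(i,j;d)$ means an $i$-centre and a $j$-centre at distance $d$:
$$\begin{array}{ll}
(1,1,2):&(1,1;a)\text{ once and }(1,2;1/a)\text{ twice},\\
(1,2,2):&(2,2;1/a^2)\text{ once and }(1,2;1)\text{ twice},\\
(1,1,3):&(1,1;b)\text{ once and }(1,3;1/b)\text{ twice}.
\end{array}$$
We reclassify the pair $(1,1;b)$ as ordinary. The other eight correspond to the eight terms of $\Psi_3$, counted with multiplicity.

An ordinary pair has $d\ge r_i+r_j$. Indeed, \eqref{eq:dist} and Lemma \ref{lem:nnn} give these lower bounds.
$$\begin{array}{|c|c|c|c|c|c|c|}
\hline
(i,j)&(1,1)&(1,2)&(2,3)&(2,2)&(1,3)&(3,3)\\
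\hline
d\ge&b&b/a&1/(ab)&b/a^2&a/b&1/b^2\\
\hline
\end{array}$$
The first three equal $r_i+r_j$. The last three exceed it by
$$b\Big(1-\frac1a\Big)^2,\qquad \frac{(a-1)(a+1-b^2)}{ab},\qquad\text{and at least }\ 2-b-\frac1{b^2},$$
and these are non-negative for $1\le a\le b\le1.4$. So an ordinary pair has $S-d\le0.06$ and $S\le1.46$. By the first inequality in \eqref{eq:lens}, its overlap is less than $0.017$.

In each term of $\Psi_3$ we have $d\le r_i+r_j$. This is immediate except for the last two kinds, where it follows from
$$2r_2\ge2-a\ge1/a^2,\qquad r_1+r_3-1/b=(b-1/b)(1-1/a)\ge0.$$
So each term bounds the corresponding overlap, and is at least $0.06\,(0.06+2S/9)$. Five of the terms have $S\ge1.06$ and exceed $0.017$. The other three have $S\ge0.66$ and exceed $0.012$.

Lemma \ref{lem:euler} selects at most $18$ orbits of pairs. If more than ten are ordinary, each extra one can be charged to an unused term of $\Psi_3$. So their total overlap is at most
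$$\Psi_3+10(0.017)+3(0.005)=\Psi_3+0.185.$$
This proves $A\ge A_3$.

If $e_2\le1.4<e_3$, omit the discs at the $3$-centres. The same argument applies, since $e_k\ge b$ for $k\ge3$. There are now at most $12$ pairs, with total overlap at most $\Psi_2+6(0.017)+0.005<\Psi_2+0.11$.
\end{proof}

\section{The comparison of length and area}

The quantity
$$\bar v=\max\Big\{v-\frac2{15},\ \frac{2v+v_0-0.1}3,\ \frac{v+2v_0}3\Big\}$$
will arise in Section 7, when we average Theorem \ref{thm:length} over three directions.

\begin{proposition}\label{pro:compare}
We have $A>0.495\,\bar v^2$.
\end{proposition}

\begin{proof}
If $e_2>1.4$, then $a=b=1.4$ and $\bar v<2.6$. Lemma \ref{lem:crude} gives $A>3.39>0.495\,(2.6)^2$.

Otherwise, put $p=1/a$ and $\Phi_j=A_j-0.495\,\bar v^2$. By Theorem \ref{thm:area}, it suffices to show that $\Phi_3(p,b)$ and $\Phi_2(p,1.4)$ are positive. We prove this on the whole rectangle $0.7\le p\le1$, $1\le b\le1.4$, using the same formulas even where $a>b$. Here are their values on a grid, rounded down.
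$$\begin{array}{|c||c|c|c|c|c||c|}
\hline
&\multicolumn{5}{c||}{\Phi_3}&\Phi_2\\
p&b=1&b=1.1&b=1.2&b=1.3&b=1.4&b=1.4\\
\hline
1.0&0.512&0.264&0.137&0.106&0.140&0.231\\
0.9&0.478&0.266&0.164&0.146&0.161&0.237\\
0.8&0.374&0.238&0.163&0.128&0.138&0.164\\
0.7&0.168&0.110&0.078&0.098&0.145&0.085\\
\hline
\end{array}$$
For example, at $p=1$ and $b=1.3$, the discs have area $5.9506$, while $\Psi_3=1.4597$ and $\bar v=2.9128$, to four places. To pass from the grid to the rectangle, we bound the second derivatives of $\Phi_j$ from above.

The functions $v=(2/p+4p+2+p^2)/3$ and $v_0=bp^2+2/b$ are convex in each variable separately. Hence so is $\bar v^2$.

The same is true of $\Psi_2$ and $\Psi_3$. The term $2\psi(S_{12},1)$ has second derivative $\frac{44}9b^2>4$ in $p$, and $\frac{44}9p^2>2$ in $b$. Every other term is a convex polynomial of degree at most two in the variable concerned, with three exceptions:
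\begin{align*}
\partial_p^2\,\psi(S_{11},1/p)&=\big(6-\tfrac{40}9pS_{11}\big)p^{-4},\\
\partial_p^2\,\psi(S_{22},p^2)&=\tfrac{88}9b^2-\tfrac{80}3bp+\tfrac{40}9b+12p^2-\tfrac4{15},\\
\partial_b^2\,\psi(S_{13},1/b)&=\tfrac{22}9(1-p)^2+6(1-p)\big(1-\tfrac{11}9p\big)b^{-4}+\tfrac1{75}(22p-20)b^{-3}.
\end{align*}
Each of these exceeds $-1$. The first is negative only if $p>0.92$, and then it exceeds $-0.7$. The second is smallest at $p=1$, where it is a quadratic in $b$ with minimum greater than $-0.9$. In the third, each summand exceeds $-0.07$. So the term $2\psi(S_{12},1)$ outweighs the exceptions.

Only the area of the discs remains. Since $0<R_3\le0.53$ on the rectangle,
\begin{align*}
\partial_p^2\Phi_j&\le4\pi\big(b^2+(b-1/b)^2\big)<30.6,\\
\partial_b^2\Phi_3&\le4\pi\big(\tfrac14+(p-\tfrac12)^2+(2p-\tfrac12)^2+1.06\,p\big).
\end{align*}
The last bound is less than $48$, and it is less than $30.2$ when $p\le0.8$.

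On an interval of length $0.1$, a function with second derivative at most $C\ge0$ falls at most $C/800$ below the smaller of its endpoint values. Apply this in each variable in turn. On grid cells with $p\ge0.8$, the total loss is less than $0.099$, and all the tabulated values are at least $0.106$. On cells with $p\le0.8$, the loss is at most $0.076$, and all the tabulated values are at least $0.078$.
\end{proof}

\section{Counting the slopes}

By Theorem \ref{thm:square}, the hypothesis of Theorem \ref{thm:three} implies our standing assumption that there is no short square. We prove its conclusions under that assumption.

\begin{proof}[Proof of Theorem \ref{thm:three}]
Since $2a+4/a\ge4\sqrt2$, we have $v>2.7$, and so $\bar v\ge v-\frac2{15}>0.95\,v$. Proposition \ref{pro:compare} gives $A>\frac49v^2$. By Theorem \ref{thm:length}, an exceptional slope has $|s|\le2v<3\sqrt A$.

Suppose that exceptional slopes $s_0,s_1,s_2$ have pairwise intersection number $7$. After changing signs and order, $s_0+s_1+s_2=0$ and $\im(\bar s_0s_1)=7A$. Let $\omega=e^{2\pi i/3}$. Then $s_k=\omega^k\mu+\omega^{-k}\nu$ for some $\mu,\nu\in\mathbb C$, and
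$$7A=\tfrac{\sqrt3}2\big(|\mu|^2-|\nu|^2\big)\le\tfrac{\sqrt3}2|\mu|^2.$$
Put $\theta_k=\arg\mu+2\pi k/3$. Theorem \ref{thm:length} gives
\begin{equation}\label{eq:avg}
|\mu|=\frac13\sum_{k=0}^2\re(e^{-i\theta_k}s_k)\le\frac23\sum_{k=0}^2\max\{v_0,\ v-\tfrac45\sigma(\theta_k)\}.
\end{equation}
The distances from the $\theta_k$ to the nearest multiples of $\pi/2$ are $\tau$, $\pi/6-\tau$ and $\pi/6+\tau$, for some $\tau\in[0,\pi/12]$. So the three numbers $\sigma(\theta_k)$ have sum $\frac12+2\sin^2\tau\ge\frac12$. Any two of them have sum at least $2\sin^2(\pi/12)>\frac18$.

The second entry of the maximum in \eqref{eq:avg} is the larger for three values of $k$, for two, or for at most one. These cases give the three terms in the definition of $\bar v$, so $|\mu|\le2\bar v$. Hence
$$A\le\frac{2\sqrt3}7\,\bar v^2<0.495\,\bar v^2,$$
contrary to Proposition \ref{pro:compare}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:ten} and \ref{thm:eight} when there is no short square]
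Two exceptional slopes satisfy $\Delta(s_1,s_2)\le|s_1||s_2|/A<9$. This is Theorem \ref{thm:eight}.

A shortest non-zero vector $m\in\Lambda$ has $|m|^2\le2A/\sqrt3$. So every exceptional slope has $\Delta(s,m)<3(2/\sqrt3)^{1/2}<4$. Write slopes as fractions, with $m=\infty$. The finite exceptional slopes then have denominator $1$, $2$ or $3$.

Suppose that none has denominator $3$, and that $j$ have denominator $2$. We count as in \cite{Ic}. By Theorem \ref{thm:eight}, $j\le3$. If $j=0$, there are at most nine exceptional integers. If $j>0$, each exceptional integer is within $7/2$ of each of the $j$ half-integers, so there are at most $9-j$ of them. Including $\infty$, the total is at most $10$.

Otherwise, after a change of coordinate $r\mapsto\pm r+n$ with $n\in\mathbb Z$, the slope $\frac13$ is exceptional. By Theorem \ref{thm:eight}, all exceptional slopes are among the thirteen slopes
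$$\infty,\quad-2,\,-1,\,0,\,1,\,2,\,3,\quad-\tfrac12,\,\tfrac12,\,\tfrac32,\quad-\tfrac13,\,\tfrac13,\,\tfrac23.$$
If $-\frac13$ is exceptional, then Theorem \ref{thm:eight} excludes $3$, $\frac32$ and $\frac23$. If it is not, consider the disjoint triples $\{\frac13,-2,\frac32\}$ and $\{\frac23,3,-\frac12\}$. Each has pairwise intersection number $7$, so each contains a slope that is not exceptional. In both cases at most ten slopes remain.
\end{proof}

\section{The fillings of the Whitehead link}

We now drop the standing assumption. A short square first determines the cusp lattice, and then the manifold.

\begin{lemma}\label{lem:lattice}
Suppose that there is a short square, and use a coordinate adapted to the class of its sides. Then there is $x\in X$ such that $\Lambda$ has basis $2x$, $2/x$. The diagonals of the square have rescaled brackets $\pm x$ and $\pm2/x$.
\end{lemma}

\begin{proof}
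Let $\xi_1,\dots,\xi_4$ be the horoballs, and write $[ij]$ for their rescaled brackets. Choose signs so that $[12]=[23]=[34]=1$. The Pl\"ucker relation gives $[13][24]=1-[41]$. The left side is non-zero, so $[41]=-1$. Let $h_i$ be the corner of $(\xi_i,\xi_{i+1},\xi_{i-1})$ at $\xi_i$. By \eqref{eq:corner},
$$h_1=h_3=[42],\qquad h_2=h_4=[31],\qquad h_1h_2=2.$$

Recall that $h_i\in\Lambda$ exactly when $\xi_i$ is a source or a sink of the oriented square. If there are no sources or sinks, then $h_1,h_2$ both lie in $X$ or both lie in $-X$. So $\Gamma$ contains $g_{h_1}g_{h_2}$ or $g_{-h_1}g_{-h_2}$, of trace $h_1h_2-2=0$. If all four vertices are sources or sinks, then $\Gamma$ contains $w\mapsto w+h_1$. It also contains $w\mapsto w/(1-h_2w)$, the conjugate of $w\mapsto w+h_2$ by any $g_x$. Their product again has trace $0$. Both cases are impossible, as $\Gamma$ is torsion-free.

Since opposite corners are equal, there is one source and one sink, and they are opposite. Of the other two corners, one is in $X$ and the other is in $-X$. Their common value $x$ therefore has $\pm x\in X$. So $2x\in\Lambda$, and also $2/x\in\Lambda$.

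Suppose that $2x$ and $2/x$ are multiples $km$ and $jm$ of one primitive vector $m$. Then $k$ is odd, because $x\notin\Lambda$, and so $m/2\in X$. The class of the square has lambda length at most $1.4$, so \eqref{eq:corner} gives $|m/2|\ge1/1.4$. Thus $|m|^2>2$. From $jkm^2=4$ we get $|jk|=1$ and $x^2=\pm1$. But then $g_x$ or $g_xg_{-x}$ has trace $\pm1$, which is impossible.

So $2x$ and $2/x$ span a sublattice of co-area at most $4$. Rescaling has not decreased areas, so $\Lambda$ has co-area more than $2$, by Lemma \ref{lem:crude}. The sublattice therefore has index $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:square}]
Take $x$ as in Lemma \ref{lem:lattice}. Then $x^2$ is not real. Replacing $M$ by its mirror image if necessary, we may assume that $\im x^2>0$. Choose $z$ with $z-1/z=x^2$, and note that $\im z>0$. Put
$$P=(z+1)/x,\qquad Q=(z-1)/x.$$
Since $\im(Q/P)>0$, the points $P,Q,-P,-Q$ run anticlockwise around $0$. Join each consecutive pair to $0$ and $\infty$. The four resulting ideal tetrahedra form an octahedron, which need not be convex.

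The group $\Gamma$ contains $t(w)=w+2/x$, $g=g_x$, $g'=g_{-x}$ and $k=g^{-1}tg$. Using $x^2z=z^2-1$, one checks that they pair the faces of the octahedron:
\begin{align*}
t&\colon(\infty,Q,-P)\mapsto(\infty,P,-Q),& g&\colon(0,P,-Q)\mapsto(\infty,Q,P),\\
k&\colon(0,Q,P)\mapsto(0,-P,-Q),& g'&\colon(0,-P,Q)\mapsto(\infty,-Q,-P).
\end{align*}
Each pairing reverses the boundary orientation. Let $W$ be the quotient. The twelve edges of the octahedron fall into three cycles of four, with cycle relations
\begin{equation}\label{eq:rel}
t=gkg^{-1},\qquad t=g'kg'^{-1},\qquad g'=kgt.
\end{equation}
These hold in $\Gamma$, so the angle sum around each cycle is a positive multiple of $2\pi$. The four tetrahedra have total dihedral angle $8\pi$, of which $2\pi$ lies around the axis from $0$ to $\infty$. So each cycle has angle sum exactly $2\pi$. Thus $W$ is a hyperbolic manifold, possibly incomplete, with a local isometry $W\to\mathbb H^3/\Gamma$.

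The topology of $W$ does not depend on $z$. Eliminating $k$ and $g'$ from \eqref{eq:rel} leaves the single relation that $t$ commutes with $g^{-1}tg^2tg^{-1}$. In terms of $u=(gt)^{-1}$,
$$\pi_1(W)=\langle\,t,u\mid[\,t,\ utu^{-1}t^{-1}u^{-1}tu\,]=1\,\rangle.$$
This is the standard two-bridge presentation of the Whitehead link group \cite[\S4.5]{MR}. When $z=i$, the octahedron is regular and the gluing is complete. By Mostow--Prasad rigidity, $W$ is homeomorphic to the Whitehead link complement.

One end of $W$ comes from the vertices $0$ and $\infty$. Its holonomy is generated by $t$ and $gg'^{-1}$, the translations by $2/x$ and $2x$. By Lemma \ref{lem:lattice}, this end is a cusp that maps homeomorphically onto the cusp of $M$. The other end comes from $\pm P$ and $\pm Q$. Its holonomy fixes $P$ and contains $tg$, whose derivative at $P$ is $P^{-2}$. This derivative equals $1$ only if $z=i$.

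Suppose that $z=i$. Then $|x|=|2/x|=\sqrt2$, so both diagonals of the square have greater lambda length than its sides. As the square is short, its sides lie in $\OO(1)$. Hence $A=4$, and the cusp of $M$ has volume $2$. But $W$ is now complete, so it covers the interior of $M$. The degree is at least $2$, since $W$ has two cusps. This is impossible, because the regular ideal octahedron has volume $3.66\ldots<4$.

So $tg$ is loxodromic. The holonomy of the second end lies in the stabiliser of $P$ in $\Gamma$, and is therefore an infinite cyclic group of loxodromics. By Thurston's description of such ends \cite[Chapter 4]{Th}, the metric completion $\overline W$ is a Dehn filling of $W$, whose core is a closed geodesic with cone angle a positive multiple of $2\pi$. The local isometry extends to a proper branched covering $\overline W\to\mathbb H^3/\Gamma$. A point far out in the cusp of $M$ has just one preimage. So this map has degree $1$ and is a homeomorphism.
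\end{proof}

It remains to quote the classification of the exceptional fillings of the Whitehead link exterior, which we now denote by $W$. In the notation and slope coordinates of \cite{MP}, this manifold is $N(1)$. The following statement is the case of \cite[Theorems 1.2 and 1.3]{MP} in which one filling coefficient is $1$.

\begin{theorem}[Martelli and Petronio]\label{thm:MP}
Let $E=\{\infty,-3,-2,-1,0,1\}$. The manifold $W(r)$ is hyperbolic exactly when $r\notin E$. For $r,s\notin E$, the manifold $W(r,s)$ is hyperbolic unless, up to order, $(r,s)$ is one of
$$(2,2),\ (2,3),\ (2,4),\ (2,5),\ (3,3),\ (-4,-\tfrac12),\ (-4,-\tfrac13),\ (-\tfrac32,-\tfrac52).$$
\end{theorem}

If there is a short square, then $M=W(r)$ for some $r\notin E$. So its exceptional slopes all lie in one of the sets
$$E\cup\{2,3,4,5\},\qquad E\cup\{-\tfrac12,-\tfrac13\},\qquad E\cup\{-\tfrac32,-\tfrac52\},\qquad E\cup\{-4\}.$$
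Each set has at most ten elements, and their largest intersection numbers are $8$, $8$, $7$ and $5$ respectively. Together with Section 7, this proves Theorems \ref{thm:ten} and \ref{thm:eight} for every $M$. \qed

\end{document}
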